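\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}

\title[Lipschitz density via weak* derivatives]{Lipschitz density for Heisenberg group valued Sobolev maps via weak* derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Lipschitz maps from a compact manifold of dimension $n\geq 2$ to the first Heisenberg group are dense in $W^{1,p}$ if and only if $p\geq 2$. This answers a question of DeJarnette, Haj{\l}asz, Lukyanenko and Tyson for that group. For the second Heisenberg group we show that density fails whenever $2\leq p<n$.
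\end{abstract}

\maketitle

\section{Introduction}
\subsection{Objective}
Let $M$ be a compact connected Riemannian manifold of dimension $n$, possibly with boundary, and let $p\in[1,\infty)$. When $X$ is a closed manifold, the works of Bethuel \cite{Bet91} and Hang--Lin \cite{HL03} determine whether Lipschitz maps are dense in $W^{1,p}(M;X)$. DeJarnette, Haj{\l}asz, Lukyanenko and Tyson \cite{DHLT14} asked for which $n$ and $p$ density holds when $X$ is the Heisenberg group $\Hb^m$ with its Carnot--Carath\'eodory metric. They proved that it holds if $n\leq m$ and fails if $m\leq p<m+1\leq n$. Haj{\l}asz, Schikorra and Tyson \cite{HST14} showed that it also fails if $m$ is even and $2m-1\leq p<2m\leq n$. To our knowledge these are the only cases decided in the literature. In particular, for $\Hb^1$ the question was open whenever $n\geq 2$ and $p\geq 2$. The density theorem of Haj{\l}asz--Schikorra \cite{HS14} for Lipschitz $(n-1)$-connected targets does not apply there, because $\Hb^1$ is not Lipschitz simply connected.

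The main objective of this article is to settle the question for $\Hb^1$. Our tool is the approach of Creutz and Evseev \cite{CE21}. They found that the definition of $W^{1,p}(M;X)$ used in \cite{DHLT14}, taken literally, admits only constant maps, and they repaired it by means of weak* derivatives. In their approach a sequence of scalar Sobolev functions with a common gradient bound is a Sobolev map into $\ell^\infty$, even though its derivative need not be strongly measurable. We use this to construct new maps. Given $u\colon M\to \Hb^1$, we assemble a map into $\ell^\infty$ from all scalar functions whose differentials are dominated by the weak* differential of $u$. If $p\geq 2$ and $H^1(M;\R)=0$, then the image of this map turns out to be a tree, and maps into trees are easy to approximate.

\subsection{Definitions and main results}
Let $X$ be a complete separable metric space. We fix an isometric embedding of $X$ into $\ell^\infty$, for instance a Kuratowski embedding, and regard $X$ as a closed subset of $\ell^\infty$. In general Lipschitz density depends on the embedding \cite{Haj11}, but the results below hold for every choice. By $\Omega$ we always denote either a bounded convex domain in $\R^n$ or a manifold $M$ as above.

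\begin{defn}\label{def:sob}
The space $W^{1,p}_*(\Omega;\ell^\infty)$ consists of those maps $u=(u_i)_{i\in\mathbb N}$ in the Bochner space $L^p(\Omega;\ell^\infty)$ for which every $u_i$ lies in $W^{1,p}(\Omega)$ and
\[
|\nabla u|:=\sup_{i}|du_i|\in L^p(\Omega).
\]
It is normed by $\|u\|_{W^{1,p}_*}:=\|u\|_{L^p}+\||\nabla u|\|_{L^p}$. The subset of maps with values in $X$ is denoted by $W^{1,p}_*(\Omega;X)$.

The \emph{weak* differential} of $u$ at $x$ is the linear map $\nabla u(x)\colon e\mapsto ((du_i)_x(e))_{i\in\mathbb N}$. We say that $u$ has \emph{rank at most one} if $\nabla u(x)$ has rank at most one for a.e.\ $x$.
\end{defn}

Testing the Gelfand integrals in \cite{CE21} against the unit vectors of $\ell^1$ shows that on Euclidean domains this is the space introduced there, with an equivalent norm. By \cite[Theorem 1.4]{CE21} it agrees with the Reshetnyak--Sobolev space. Our first main result is the following.

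\begin{thm}\label{thm:H1}
Let $n\geq 2$ and $p\in[1,\infty)$. Then Lipschitz maps $M\to\Hb^1$ are dense in $W^{1,p}_*(M;\Hb^1)$ if and only if $p\geq 2$.
\end{thm}

The new part is the density for $p\geq 2$. It uses only that $\Hb^1$ is purely $2$-unrectifiable \cite{AK00}. Here $X$ is called \emph{purely $k$-unrectifiable} if every Lipschitz image in $X$ of a subset of $\R^k$ is $\mathcal H^k$-null.

\begin{thm}\label{thm:approx}
Let $p\in[2,\infty)$ and let $u\in W^{1,p}_*(M;X)$ have rank at most one. Then for every $\varepsilon>0$ there is a Lipschitz map $v\colon M\to X$ of rank at most one such that
\[
\|u-v\|_{W^{1,p}_*}+|\{u\neq v\}|<\varepsilon.
\]
In particular, if $X$ is purely $2$-unrectifiable, then Lipschitz maps are dense in $W^{1,p}_*(M;X)$.
\end{thm}

No connectivity is required of $X$, and the critical exponent $p=n$ is allowed. For general targets density can fail at that exponent \cite{Haj09}.

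Behind Theorem~\ref{thm:approx} is a structure theorem. Wenger and Young \cite{WY14} proved that Lipschitz maps from suitably simply connected spaces to purely $2$-unrectifiable spaces factor through metric trees. See \cite{Zus15} for H\"older maps, \cite{EH22} for Lipschitz maps of rank at most one, and \cite{GH23} for an application to smooth approximation. We obtain such a factorization for Sobolev maps, which may be unbounded and discontinuous.

\begin{thm}\label{thm:tree}
Let $p\in[2,\infty)$ and assume that $H^1(\Omega;\R)=0$. Then $u\in W^{1,p}_*(\Omega;X)$ has rank at most one if and only if there are a complete separable metric tree $T\subset\ell^\infty$, a map $\varphi\in W^{1,p}_*(\Omega;T)$ and a $1$-Lipschitz map $\psi\colon T\to X$ such that $u=\psi\circ\varphi$ almost everywhere. In this case one can arrange that $|\nabla\varphi|=|\nabla u|$ almost everywhere.
\end{thm}

The map $x\mapsto x/|x|$ from the disc to the circle shows that the bound $p\geq 2$ is sharp. Our last main result shows that among the Heisenberg groups $\Hb^1$ is exceptional.

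\begin{thm}\label{thm:nondense}
Let $m,j\geq 1$ be integers and $k:=j(m-1)+1$. If $k\leq p<k+1\leq n$, then Lipschitz maps are not dense in $W^{1,p}_*(M;\Hb^m)$. In particular, they are not dense in $W^{1,p}_*(M;\Hb^2)$ for any $p\in[2,n)$.
\end{thm}

The case $j=1$ is due to \cite{DHLT14}, and the case of $j=2$ and even $m$ is due to \cite{HST14}. As far as we know, the other cases with $m\geq 2$ are new. For $m\geq 2$ our results do not answer the question of \cite{DHLT14} completely, since we do not treat the remaining exponents.

\subsection{Organization}
Section~\ref{sec:2} collects auxiliary results on weak* differentials and on metric trees. Section~\ref{sec:3} concerns maps of rank at most one. There we first prove Theorem~\ref{thm:tree} in Section~\ref{sec:3.1}, which is the most original part of the article, and then deduce Theorem~\ref{thm:approx} in Section~\ref{sec:3.2}. In Section~\ref{sec:4} we turn to Heisenberg groups. We construct horizontal spheres with a nonzero integral invariant in Section~\ref{sec:4.1}, and prove Theorems~\ref{thm:nondense} and~\ref{thm:H1} in Section~\ref{sec:4.2}.

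\subsection{Attributions and remarks}
Recognizing a tree by the vanishing of integrals over its closed curves is an idea of \cite{WY14}. There the tree is defined through lengths of image curves. We define it by duality instead, in the manner of the intrinsic metric of a Dirichlet form \cite{Stu94}. The truncation in Section~\ref{sec:3.2} is the standard one by maximal functions, as in \cite{Haj96,HS14}. Coordinatewise derivatives of maps into $\ell^\infty$ also appear in \cite{AK00} and recently in \cite{EGH26}.

The invariants in Section~\ref{sec:4} are the classical integral formulas for iterated Whitehead products, see \cite{Sul77} and, for Sobolev maps between manifolds, \cite{HR08}. That a rank bound can replace the closedness of forms on the target was observed for the Hopf invariant in \cite{HST14}. Horizontal spheres like the ones we start from were used in \cite{BF09,DHLT14}.

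\section{Calculus of $\ell^\infty$-valued functions}\label{sec:2}
In this section $p\in[1,\infty)$. We will often use \emph{locality}: two scalar Sobolev functions have the same differential almost everywhere on the set where they agree. Arguing coordinatewise, the same holds for weak* differentials.

\subsection{Weak* differentials}
We write $\cM g$ for the Hardy--Littlewood maximal function of the zero extension of $g$.

\begin{lem}\label{lem:seq}
Let $u_i\in W^{1,p}(\Omega)$, $i\in\mathbb N$, satisfy $g:=\sup_i|du_i|\in L^p(\Omega)$ and $\sup_i|\int_\Omega u_i|<\infty$. Then $u:=(u_i)$ lies in $W^{1,p}_*(\Omega;\ell^\infty)$. If $\Omega$ is a convex domain, then there are a constant $C=C(\Omega)$ and a null set $N$ such that
\begin{equation}\label{eq:pointwise}
\|u(x)-u(y)\|\leq C|x-y|\,(\cM g(x)+\cM g(y))\quad\text{for all }x,y\in\Omega\setminus N.
\end{equation}
\end{lem}
\begin{proof}
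Let $\Omega$ be a convex domain. For each single $u_i$, inequality \eqref{eq:pointwise} is the usual pointwise Sobolev inequality, see \cite{Haj96} and \cite[Chapter 8]{HKST15}. Taking the supremum over $i$ gives \eqref{eq:pointwise} for $u$. Furthermore, by \cite[Lemmas 7.12 and 7.16]{GT01}, the difference between $u_i$ and its mean value is bounded by a multiple of $\int_\Omega|x-y|^{1-n}g(y)\,dy$, and this function lies in $L^p(\Omega)$. Hence $\sup_i|u_i|\in L^p(\Omega)$. By \eqref{eq:pointwise}, $u$ is Lipschitz on each of countably many measurable sets that cover almost all of $\Omega$. So $u$ is measurable and essentially separably valued.

If $\Omega$ is a manifold, we apply this in finitely many charts. The mean values of the $u_i$ over these charts are uniformly bounded by the Poincar\'e inequality on $\Omega$.
\end{proof}

The next lemma rests on the fact, used throughout \cite{CE21}, that the norm of the weak* derivative controls the metric speed.

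\begin{lem}\label{lem:chain}
Let $u\in W^{1,p}_*(\Omega;X)$ and let $f\colon X\to\R$ be $1$-Lipschitz. Then $f\circ u\in W^{1,p}(\Omega)$, and for a.e.\ $x$ one has
\[
|d(f\circ u)_x(e)|\leq\|\nabla u(x)e\|\quad\text{for all }e.
\]
Consequently, if $\psi\colon X\to\ell^\infty$ is $1$-Lipschitz, then $\psi\circ u\in W^{1,p}_*(\Omega;\ell^\infty)$ and $|\nabla(\psi\circ u)|\leq|\nabla u|$ almost everywhere.
\end{lem}
\begin{proof}
We may assume that $\Omega$ is a convex domain. Fix $e\in\R^n$. On almost every line parallel to $e$, all $u_i$ have absolutely continuous representatives and $\|\nabla u\,e\|$ is integrable. We apply the fundamental theorem of calculus and take the supremum over $i$. This shows that on such a line $u$ has a representative with
\begin{equation}\label{eq:line}
\|u(x+te)-u(x+se)\|\leq\int_s^t\|\nabla u(x+re)e\|\,dr\quad\text{for }s<t.
\end{equation}
The same bound then holds for $f\circ u$. Since $f\circ u\in L^p(\Omega)$, it has a weak derivative in direction $e$ that is bounded by $\|\nabla u\,e\|$. Now let $e$ range over $\mathbb Q^n$. For the last statement apply this to the coordinates of $\psi$.
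\end{proof}

\begin{lem}\label{lem:rank}
Let $X$ be purely $k$-unrectifiable, $u\in W^{1,p}_*(\Omega;X)$, and let $f\colon X\to\R^k$ be Lipschitz. Then $D(f\circ u)$ has rank less than $k$ almost everywhere. In particular, if $k=2$ then $u$ has rank at most one.
\end{lem}
\begin{proof}
Again let $\Omega$ be a convex domain, and suppose the claim fails. By \eqref{eq:pointwise} there is a compact set $A$ of positive measure on which $u$ is Lipschitz and on which a fixed $k\times k$ minor of $D(f\circ u)$ does not vanish. Extend $f\circ u|_A$ to a Lipschitz map $G\colon\R^n\to\R^k$. By locality $DG=D(f\circ u)$ a.e.\ on $A$. By Fubini's theorem there is a $k$-plane $P$ such that $G|_P$ has nonzero Jacobian on a subset of $A\cap P$ of positive $\mathcal H^k$-measure. By the area formula $f(u(A\cap P))$ has positive measure. Hence $\mathcal H^k(u(A\cap P))>0$, which is a contradiction. The last statement follows by taking for $f$ all pairs of coordinates.
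\end{proof}

\subsection{Metric trees}
A \emph{metric tree} is a uniquely geodesic metric space in which the union of two geodesic segments that meet exactly in a common endpoint is again a geodesic segment.

\begin{lem}\label{lem:noloop}
A length space that contains no rectifiable simple closed curve is a metric tree.
\end{lem}
\begin{proof}
Every rectifiable path between two distinct points contains an arc that joins them and is not longer. The union of two different arcs with the same endpoints contains a simple closed curve. Hence any two distinct points are joined by exactly one rectifiable arc, and this arc is a geodesic. Two geodesic segments that meet exactly in a common endpoint form a rectifiable arc, and thus a geodesic.
\end{proof}

We will need three standard properties of a complete metric tree $T$.
\begin{enumerate}[(T1)]
\item Let $[a,b]_t$, $t\in[0,1]$, be the constant speed geodesic from $a$ to $b$. By convexity of the metric \cite[Proposition II.2.2]{BH99},
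\[
d([a,b]_t,[a',b']_{t'})\leq d(a,a')+d(b,b')+|t-t'|\,d(a,b).
\]
\item Every $L$-Lipschitz map from a subset of a metric space to $T$ has an $L$-Lipschitz extension to the whole space, because $T$ is hyperconvex \cite{Kirk98}. This also applies to closed balls in $T$, which are complete metric trees themselves.
\item $T$ is purely $2$-unrectifiable. Otherwise, by Kirchheim's theorem \cite{Kir94}, some normed plane would inherit the four point condition of $0$-hyperbolicity from $T$, which is impossible.
\end{enumerate}

\section{Sobolev maps of rank at most one}\label{sec:3}
In this section $p\in[2,\infty)$.

\subsection{Factorization through a tree}\label{sec:3.1}
Assume that $H^1(\Omega;\R)=0$ and that $u\in W^{1,p}_*(\Omega;X)$ has rank at most one. Define
\[
\cF:=\left\{F\in W^{1,p}(\Omega)\ :\ |dF_x(e)|\leq\|\nabla u(x)e\|\ \text{ for a.e.\ $x$ and all $e$}\right\}.
\]
For $F\in\cF$ the covector $dF_x$ vanishes on the kernel of $\nabla u(x)$, which has codimension at most one. Hence
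\begin{equation}\label{eq:wedge}
dF\wedge dG=0\quad\text{a.e., for all }F,G\in\cF.
\end{equation}
Choose a sequence $(\varphi_i)$ that is dense in $\{F\in\cF:\int_\Omega F=0\}$ with respect to the norm of $W^{1,p}(\Omega)$. By Lemma~\ref{lem:seq} the map $\varphi:=(\varphi_i)$ lies in $W^{1,p}_*(\Omega;\ell^\infty)$, and by construction
\begin{equation}\label{eq:dom}
\|\nabla\varphi(x)e\|\leq\|\nabla u(x)e\|\quad\text{for a.e.\ $x$ and all $e$.}
\end{equation}
Let $T\subset\ell^\infty$ be the essential image of $\varphi$, that is, the set of points all of whose neighborhoods have preimages of positive measure. Since $\varphi$ is essentially separably valued, $T$ is closed and separable, and after a change on a null set $\varphi$ takes values in $T$. The image of every set of full measure is dense in $T$. We write $d$ for the metric of $T$.

\begin{lem}\label{lem:dict}
A function $F$ lies in $\cF$ if and only if $F=f\circ\varphi$ a.e.\ for some $1$-Lipschitz function $f\colon T\to\R$. If $f\colon T\to\R$ is continuous and $f\circ\varphi\in\cF$, then $f$ is $1$-Lipschitz.
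\end{lem}
\begin{proof}
If $f$ is $1$-Lipschitz, then $f\circ\varphi\in\cF$ by Lemma~\ref{lem:chain} and \eqref{eq:dom}. Conversely let $F\in\cF$. Up to an additive constant, $F$ is the almost everywhere limit of a sequence of coordinates of $\varphi$. Hence $|F(x)-F(y)|\leq d(\varphi(x),\varphi(y))$ for all $x,y$ outside a null set. So $f(\varphi(x)):=F(x)$ defines a $1$-Lipschitz function on a dense subset of $T$, which extends to $T$. The last statement follows because two continuous functions on $T$ coincide if their compositions with $\varphi$ agree almost everywhere.
\end{proof}

\begin{lem}\label{lem:length}
$T$ is a length space.
\end{lem}
\begin{proof}
Fix $z_0,z_1\in T$, $\varepsilon>0$ and $L>d(z_0,z_1)$. For $z\in T$ let $\rho(z)\in[0,\infty]$ be the infimum of the sums $\sum_a d(w_{a-1},w_a)$ over all finite chains $(w_a)$ in $T$ from $z_0$ to $z$ whose steps are shorter than $\varepsilon$. Set $f:=\min\{\rho,L\}$. Then
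\[
|f(z)-f(z')|\leq d(z,z')\quad\text{whenever }d(z,z')<\varepsilon.
\]
Since $f$ is bounded, it is Lipschitz, and so $f\circ\varphi\in W^{1,p}(\Omega)$. On each open ball of radius $\varepsilon/2$ the function $f$ agrees with a $1$-Lipschitz function defined on all of $T$. Countably many such balls cover $T$, so locality and Lemma~\ref{lem:dict} give $f\circ\varphi\in\cF$. By the last statement of Lemma~\ref{lem:dict}, $f$ is $1$-Lipschitz. Thus $\rho(z_1)\leq d(z_0,z_1)$.

A nearly optimal chain from $z_0$ to $z_1$ therefore contains a point at distance at most $d(z_0,z_1)/2+2\varepsilon$ from both ends. A complete metric space with such approximate midpoints is a length space, see \cite[Theorem 2.4.16]{BBI01}.
\end{proof}

The next lemma is the key step, and the place where the assumptions $p\geq2$ and $H^1(\Omega;\R)=0$ are used. Note that it concerns every curve in $T$, and not just images of curves in $\Omega$.

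\begin{lem}\label{lem:exact}
Let $f\colon T\to[0,1]$ be Lipschitz and $h\colon T\to\R$ be $1$-Lipschitz. Then for every closed Lipschitz curve $c\colon[0,1]\to T$ one has
\[
\int_0^1 f(c(t))\,(h\circ c)'(t)\,dt=0.
\]
\end{lem}
\begin{proof}
Set $F:=f\circ\varphi$ and $G:=h\circ\varphi$. Both lie in $W^{1,2}(\Omega)$, so smooth approximation gives $d(F\,dG)=dF\wedge dG$ in the sense of distributions. As $G$ and a positive multiple of $F$ lie in $\cF$, the form $F\,dG$ is closed by \eqref{eq:wedge}. A closed $1$-form in $L^p$ has a primitive in $W^{1,p}$ on bounded convex domains \cite{IL93}. Since $H^1(\Omega;\R)=0$, such local primitives can be glued to a primitive in $W^{1,p}(\Omega)$. This primitive lies in $\cF$ because $|F|\leq 1$. Hence Lemma~\ref{lem:dict} provides a $1$-Lipschitz function $H\colon T\to\R$ with
\begin{equation}\label{eq:prim}
d(H\circ\varphi)=(f\circ\varphi)\,d(h\circ\varphi).
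\end{equation}

Fix $z_0\in T$ and set $K:=H-H(z_0)-f(z_0)(h-h(z_0))$. We claim that
\begin{equation}\label{eq:littleo}
K(z)=o(d(z,z_0))\quad\text{as }z\to z_0.
\end{equation}
Given $\varepsilon>0$, choose $r>0$ such that $|f-f(z_0)|\leq\varepsilon$ on $B(z_0,r)$. Define Lipschitz functions on $T$ by
\[
b(z):=\varepsilon\max\{r-d(z,z_0),0\}\quad\text{and}\quad \widetilde K:=\max\{-b,\min\{K,b\}\}.
\]
On the set $\{|K|\geq b\}$ the function $\widetilde K$ equals $b$ or $-b$, and these are $\varepsilon$-Lipschitz. On the set $\{|K|<b\}$ it equals $K$. The latter set is contained in $B(z_0,r)$, and by \eqref{eq:prim}
\[
d(K\circ\varphi)=(f\circ\varphi-f(z_0))\,d(h\circ\varphi).
\]
So locality gives $\varepsilon^{-1}\widetilde K\circ\varphi\in\cF$, and by Lemma~\ref{lem:dict} the function $\widetilde K$ is $\varepsilon$-Lipschitz. Since $K(z_0)=0<b(z_0)$, one has $\widetilde K=K$ near $z_0$. This proves \eqref{eq:littleo}.

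Applying \eqref{eq:littleo} with $z_0=c(t)$ shows that $(H\circ c)'(t)=f(c(t))\,(h\circ c)'(t)$ for a.e.\ $t$. As $c$ is closed, the claim follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
If $u=\psi\circ\varphi$ factors through a tree, then $u$ has rank at most one by (T3) and Lemma~\ref{lem:rank}, applied to $\varphi$ and to pairs of coordinates of $\psi$.

Conversely let $u$ have rank at most one, and let $\varphi$ and $T$ be as above. Suppose that $T$ contains a rectifiable simple closed curve, and let $c\colon[0,1]\to T$ be a Lipschitz parametrization of it that is injective on $[0,1)$. We apply Lemma~\ref{lem:exact} to
\[
h:=d(\cdot,c(0))\quad\text{and}\quad f_l:=\max\{1-l\cdot d(\cdot,c([0,1/2])),0\},\quad l\in\mathbb N.
\]
As $l\to\infty$, the functions $f_l\circ c$ tend to $1$ on $[0,1/2]$ and to $0$ on $(1/2,1)$. Dominated convergence gives
\[
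0=\int_0^{1/2}(h\circ c)'(t)\,dt=d(c(1/2),c(0))>0,
\]
which is absurd. By Lemmas~\ref{lem:length} and~\ref{lem:noloop} we conclude that $T$ is a metric tree.

Every coordinate $u_i$ of $u$ lies in $\cF$. So $u_i=\psi_i\circ\varphi$ a.e.\ for a $1$-Lipschitz function $\psi_i\colon T\to\R$. The sequence $\psi:=(\psi_i)$ sends a dense subset of $T$ into the closed set $X\subset\ell^\infty$. Hence $\psi$ is a $1$-Lipschitz map $T\to X$ with $u=\psi\circ\varphi$ almost everywhere. Finally, $|\nabla\varphi|=|\nabla u|$ by \eqref{eq:dom} and Lemma~\ref{lem:chain}.
\end{proof}

\subsection{Lipschitz approximation}\label{sec:3.2}
Since $H^1(M;\R)$ need not vanish, we will modify $u$ in one chart at a time. We say that a Sobolev map $u$ is \emph{Lipschitz near} a point $x_0\in\overline\Omega$ if $|\nabla u|$ is essentially bounded on the intersection of $\Omega$ with some neighborhood of $x_0$.

\begin{lem}\label{lem:local}
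Let $\Omega$ be a bounded convex domain, $\chi\colon\overline\Omega\to[0,1]$ be Lipschitz and $\varepsilon>0$. If $u\in W^{1,p}_*(\Omega;X)$ has rank at most one, then there is $v\in W^{1,p}_*(\Omega;X)$ of rank at most one such that:
\begin{enumerate}[(i)]
\item $v=u$ a.e.\ on $\{\chi=0\}$;
\item $v$ is Lipschitz near $x_0\in\overline\Omega$ if $u$ is Lipschitz near $x_0$ or if $\chi=1$ near $x_0$;
\item $\|u-v\|_{W^{1,p}_*}+|\{u\neq v\}|<\varepsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $u=\psi\circ\varphi$ as in Theorem~\ref{thm:tree}, with $g:=|\nabla\varphi|=|\nabla u|$. Fix $z_0\in T$ and set $G:=\cM g+d(\varphi,z_0)$. Then $G\in L^p(\Omega)$ by the maximal theorem. Let $C$ and $N$ be as in \eqref{eq:pointwise} for $\varphi$, and for $\lambda\geq1$ let $E_\lambda:=\{G\leq\lambda\}\setminus N$. The restriction of $\varphi$ to $E_\lambda$ is $2C\lambda$-Lipschitz and takes values in $\overline B(z_0,\lambda)\subset T$. By (T2) it has a $2C\lambda$-Lipschitz extension $\varphi_\lambda\colon\Omega\to\overline B(z_0,\lambda)$. Define
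\[
\widetilde\varphi(x):=[\varphi(x),\varphi_\lambda(x)]_{\chi(x)}\quad\text{and}\quad v:=\psi\circ\widetilde\varphi.
\]
Clearly $\widetilde\varphi\in L^p(\Omega;\ell^\infty)$. By (T1) and \eqref{eq:line}, for every unit vector $e$ the map $\widetilde\varphi$ has an absolutely continuous representative on almost every line parallel to $e$, with speed at most
\[
g_\lambda:=g+2C\lambda+\operatorname{Lip}(\chi)\,d(\varphi,\varphi_\lambda).
\]
Arguing coordinatewise, we obtain $\widetilde\varphi\in W^{1,p}_*(\Omega;T)$ and $|\nabla\widetilde\varphi|\leq g_\lambda$. By Lemma~\ref{lem:chain} and Theorem~\ref{thm:tree}, the map $v$ lies in $W^{1,p}_*(\Omega;X)$, has rank at most one and satisfies $|\nabla v|\leq g_\lambda$.

Property (i) is immediate. If $\chi=1$ near $x_0$, then $v=\psi\circ\varphi_\lambda$ there. If $g$ is bounded on $\Omega\cap B(x_0,r)$, then $\varphi$ has a Lipschitz representative on this convex set, and hence $g_\lambda$ is essentially bounded there as well. This proves (ii).

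Finally, $v=u$ and $\nabla v=\nabla u$ a.e.\ on $E_\lambda$. Almost everywhere outside $E_\lambda$ one has $1\leq\lambda\leq G$, $g\leq G$ and $\|u-v\|\leq d(\varphi,\varphi_\lambda)\leq 2G$. Thus
\[
\|u-v\|_{W^{1,p}_*}^p+|\{u\neq v\}|\leq C'\int_{\{G>\lambda\}}G^p
\]
with $C'$ independent of $\lambda$. So (iii) holds for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Cover $M$ by compact sets $K_1,\dots,K_N$ such that each $K_a$ lies in a relatively open set $U_a$ that a smooth bi-Lipschitz chart identifies with a ball or a half-ball. Let $\chi_a\colon M\to[0,1]$ be Lipschitz, equal to $1$ near $K_a$ and compactly supported in $U_a$.

Set $u^{0}:=u$. Given $u^{a-1}$, apply Lemma~\ref{lem:local} in the chart $U_a$ with the function $\chi_a$. By (i) the result can be glued with $u^{a-1}$ outside $U_a$. In this way we obtain a map $u^a\in W^{1,p}_*(M;X)$ of rank at most one with
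\[
\|u^{a}-u^{a-1}\|_{W^{1,p}_*}+|\{u^a\neq u^{a-1}\}|<\varepsilon/N.
\]
By (ii) and induction, $u^a$ is Lipschitz near every point of $K_1\cup\dots\cup K_a$. By compactness $|\nabla u^N|$ is essentially bounded. Hence $u^N$ has a Lipschitz representative $v$, which takes values in the closed set $X$ and has the required properties. The last statement of the theorem follows from Lemma~\ref{lem:rank}.
\end{proof}

\section{Heisenberg group valued Sobolev maps}\label{sec:4}
We realize $\Hb^m$ as $\R^m\times\R^m\times\R$ with coordinates $(x,y,t)$. The vector fields $\partial_{x_i}+y_i\partial_t$ and $\partial_{y_i}$ form an orthonormal frame of the horizontal distribution, which is the kernel of $dt-\sum_i y_i\,dx_i$. A smooth map is \emph{horizontal} if it pulls this form back to zero. Smooth horizontal maps on compact manifolds are Lipschitz as maps into $\Hb^m$, and smooth compactly supported functions on $\Hb^m$ are Lipschitz. The space $\Hb^m$ is purely $(m+1)$-unrectifiable, see \cite{AK00} for $m=1$ and \cite{Mag04} in general.

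We write $k_i:=i(m-1)+1$ and fix $j\geq1$ and $k:=k_j$. If $m=1$ then $k_i$ does not depend on $i$, and we take $j=1$.

\subsection{Horizontal Whitehead products}\label{sec:4.1}
Fix a smooth function $\zeta\colon\R\to[0,1]$ that is positive exactly on $(1/2,\infty)$. Consider the $m$-forms
\[
\omega_1:=\zeta(t)\,dx_1\wedge\dots\wedge dx_m\quad\text{and}\quad\omega_2:=\zeta(-t)\,dx_1\wedge\dots\wedge dx_m
\]
on $\R^{2m+1}$. For a Lipschitz map $F$ into $\R^{2m+1}$ we set $\alpha:=F^*\omega_1$ and $\beta:=F^*\omega_2$. If $DF$ has rank at most $m$ almost everywhere, then $F$ pulls back all forms of degree larger than $m$ to zero. Since pullback by Lipschitz maps commutes with the exterior derivative, in this case
\begin{equation}\label{eq:closed}
d\alpha=d\beta=0\quad\text{and}\quad\alpha\wedge\beta=\beta\wedge\beta=0.
\end{equation}
A \emph{system of primitives of length $l$} for $F$ consists of forms $\eta_1,\dots,\eta_l$ such that
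\begin{equation}\label{eq:system}
d\eta_i=\gamma_i\ \text{ for }1\leq i\leq l,\quad\text{where }\gamma_1:=\alpha\text{ and }\gamma_{i+1}:=\eta_i\wedge\beta.
\end{equation}
The form $\gamma_i$ has degree $k_i$.

\begin{lem}\label{lem:whitehead}
There is a smooth horizontal map $w\colon\Sb^k\to\Hb^m$ that has a smooth system of primitives of length $j-1$ with $\int_{\Sb^k}\gamma_j\neq0$.
\end{lem}
\begin{proof}
We use induction on $j$ and prove in addition that $w$ and all $\eta_i$ vanish near some point. By stereographic projection and scaling, this is equivalent to having such data on $\R^{k_j}$ with compact support in the open ball of radius $1/2$.

For $(s_0,s)\in\Sb^m\subset\R\times\R^m$ set
\[
\sigma_1(s_0,s):=\left(s,s_0s,\tfrac{1-s_0^3}{3}\right)\quad\text{and}\quad\sigma_2(s_0,s):=\left(s,s_0s,\tfrac{-1-s_0^3}{3}\right).
\]
Both maps are horizontal because $s\cdot ds=-s_0\,ds_0$, and $\sigma_1(1,0)=\sigma_2(-1,0)=0$. For $a=1,2$ the form $\sigma_a^*\omega_a$ is nonzero and supported in an open hemisphere, on which $ds_1\wedge\dots\wedge ds_m$ does not change sign. So its integral is nonzero. Furthermore $\sigma_2^*\omega_1=0$. We precompose $\sigma_1$ and $\sigma_2$ with smooth maps of degree one that collapse a cap to the respective pole. From $\sigma_1$ we obtain the case $j=1$. From $\sigma_2$ we obtain a smooth horizontal map $\tau\colon\R^m\to\Hb^m$, compactly supported in the open ball of radius $1/2$, such that $\tau^*\omega_1=0$ and $\beta':=\tau^*\omega_2$ has nonzero integral.

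Now let $m\geq2$, and let $w$ and $\eta_1,\dots,\eta_{j-1}$ be given on $\R^{k_j}$ with supports as above. Let $\eta_j$ be any smooth primitive of $\gamma_j$ on $\R^{k_j}$. The boundary $S$ of the unit ball $D\subset\R^{k_j}\times\R^m$ is a sphere of dimension $k_{j+1}$. On $S$ the conditions $|a|<1/2$ and $|b|<1/2$ exclude each other, so
\[
\widetilde w(a,b):=\begin{cases}w(a)&\text{if }|a|<1/2,\\ \tau(b)&\text{if }|b|<1/2,\\ 0&\text{otherwise}\end{cases}
\]
defines a smooth horizontal map $S\to\Hb^m$. We regard forms on the two factors as forms on their product. Then $\widetilde w^*\omega_1=\alpha$ and $\widetilde w^*\omega_2=\beta+\beta'$ on $S$. For $i<j$ the supports of $\eta_i$ and $\beta'$ do not meet in $S$. Hence $\eta_1,\dots,\eta_j$ is a system of primitives for $\widetilde w$. The form $\eta_j\wedge\beta$ on $\R^{k_j}$ has degree $k_j-1+m>k_j$ and thus vanishes. By Stokes' theorem
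\[
\int_S\eta_j\wedge(\beta+\beta')=\int_D\gamma_j\wedge\beta'=\int_{\R^{k_j}}\gamma_j\cdot\int_{\R^m}\beta'\neq0.
\]
On the open set $\{|a|>1/2,\ |b|>1/2\}\subset S$ the map $\widetilde w$ and the forms $\eta_1,\dots,\eta_{j-1}$ vanish, while $\eta_j$ is closed and of positive degree. Subtracting an exact form supported in this set, we can make $\eta_j$ vanish near a point. This does not change $\eta_j\wedge(\beta+\beta')$, and the induction is complete.
\end{proof}

Next we express $\int\gamma_j$ in a way that behaves well under limits. By the $L^q$ Hodge theory \cite{Sco95} there is a linear operator $P$ on forms on $\Sb^k$ that is bounded from $L^q$ to $W^{1,q}$ for every $q\in(1,\infty)$ and satisfies $dP\gamma=\gamma$ for all closed forms $\gamma$ of degree strictly between $0$ and $k$.

Call a Lipschitz map $F\colon\Sb^k\to\R^{2m+1}$ \emph{admissible} if $DF$ has rank at most $m$ almost everywhere. For such $F$ define
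\[
\theta_0:=1,\qquad\theta_i:=P(\beta\wedge\theta_{i-1})\ \text{ for }1\leq i<j,\qquad I(F):=\int_{\Sb^k}\alpha\wedge\theta_{j-1}.
\]
Each $\theta_i$ lies in $W^{1,q}$ for all $q<\infty$ and hence is bounded. By \eqref{eq:closed} and induction, for $1\leq i<j$ the form $\beta\wedge\theta_{i-1}$ is closed and $d\theta_i=\beta\wedge\theta_{i-1}$. Here we used that its degree $k_i$ is less than $k$.

\begin{lem}\label{lem:invariant}
Let $F$ be admissible.
\begin{enumerate}[(i)]
\item If $\eta_1,\dots,\eta_{j-1}\in W^{1,q}$, $q>k$, is a system of primitives for $F$, then $I(F)=\pm\int_{\Sb^k}\gamma_j$.
\item If $F_l$ are admissible and uniformly bounded, $F_l\to F$ in measure, and the functions $|DF_l|^k$ are equi-integrable, then $I(F_l)\to I(F)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $1\leq i<j$ integration by parts gives
\[
\int\gamma_i\wedge\theta_{j-i}=\pm\int\eta_i\wedge\beta\wedge\theta_{j-i-1}=\pm\int\gamma_{i+1}\wedge\theta_{j-i-1}.
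\]
Chaining these identities proves (i).

For (ii), denote by $\alpha_l$, $\beta_l$ and $\theta_{i,l}$ the forms associated with $F_l$, and set $r:=k/m$. The maps $F_l$ converge weakly to $F$ in $W^{1,k}$. So the $m\times m$ minors of $DF_l$ converge to those of $DF$ in the sense of distributions \cite[Theorem 8.20]{Dac08}, and by equi-integrability also weakly in $L^r$. The coefficients of $\omega_1$ and $\omega_2$, evaluated along $F_l$, are bounded and converge in measure. Hence $\alpha_l\rightharpoonup\alpha$ and $\beta_l\rightharpoonup\beta$ in $L^r$, and the functions $|\alpha_l|^r$ and $|\beta_l|^r$ are equi-integrable. This settles the case $j=1$.

Let $j\geq2$. Then $m\geq2$, and the conjugate exponent of $r$ is $r'=k/(k_{j-1}-1)$. We first make an observation. Suppose that forms $\vartheta_l$ are bounded in $L^{r'}$ and converge in measure to a bounded form $\vartheta$. Then
\begin{equation}\label{eq:product}
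\alpha_l\wedge\vartheta_l\rightharpoonup\alpha\wedge\vartheta\quad\text{and}\quad\beta_l\wedge\vartheta_l\rightharpoonup\beta\wedge\vartheta\quad\text{in }L^1.
\end{equation}
Indeed, for $\delta>0$ the measure of $\{|\vartheta_l-\vartheta|>\delta\}$ tends to zero. By H\"older's inequality and equi-integrability, so does the integral of $|\alpha_l||\vartheta_l-\vartheta|$ over this set. Thus $\alpha_l\wedge(\vartheta_l-\vartheta)\to0$ in $L^1$, while $\alpha_l\wedge\vartheta\rightharpoonup\alpha\wedge\vartheta$. The same argument applies to $\beta_l$.

We now show by induction on $i<j$ that $\theta_{i,l}\to\theta_i$ in measure and that $(\theta_{i,l})_l$ is bounded in $L^{k/(k_i-1)}$, a space which is contained in $L^{r'}$. For $i=0$ this is trivial, with the exponent read as $\infty$. Assume it holds for $i-1$. Since $m+k_{i-1}-1=k_i$, the forms $\beta_l\wedge\theta_{i-1,l}$ are bounded in $L^{k/k_i}$, and $1<k/k_i<k$. By \eqref{eq:product} they converge weakly in this space to $\beta\wedge\theta_{i-1}$. Hence $\theta_{i,l}\rightharpoonup\theta_i$ in $W^{1,k/k_i}$. The Sobolev and Rellich theorems now give the claim for $i$. Finally, \eqref{eq:product} with $\vartheta_l=\theta_{j-1,l}$ shows that $I(F_l)\to I(F)$.
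\end{proof}

\subsection{Failure of density}\label{sec:4.2}
The map $w$ from Lemma~\ref{lem:whitehead} is admissible by Lemma~\ref{lem:rank}, and $I(w)\neq0$ by Lemma~\ref{lem:invariant}(i). We will show that the cone over $w$ cannot be approximated.

\begin{proof}[Proof of Theorem~\ref{thm:nondense}]
Extend $M$ slightly beyond its boundary, and choose a smooth map $\Theta$ into $\R^{k+1}$ that is a co\-or\-dinate projection in some interior chart of $M$. After subtracting a small constant, we may assume by Sard's theorem that $0$ is a regular value. Set
\[
u:=w(\Theta/|\Theta|).
\]
The zero set of $\Theta$ is a submanifold of codimension $k+1\geq2$. Outside of it $u$ is locally Lipschitz with $|\nabla u|\leq C/|\Theta|$. As $u$ is bounded and $p<k+1$, it follows that $u\in W^{1,p}_*(M;\Hb^m)$. After translating and rescaling, the chart contains the ball $B$ of radius $2$ about the origin of $\R^{k+1}\times\R^{n-k-1}$, and $u(a,b)=w(a/|a|)$ on $B$.

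Suppose that Lipschitz maps $v_l\colon M\to\Hb^m$ converge to $u$ in $W^{1,p}_*$. Then $\|v_l-u\|\to0$ and $|\nabla v_l|\to|\nabla u|$ in $L^p(B)$. Choose a smooth compactly supported map $\Phi\colon\Hb^m\to\R^{2m+1}$ that is the identity on the image of $w$, and set $F_l:=\Phi\circ v_l$. The maps $F_l$ are Lipschitz and uniformly bounded. By Lemmas~\ref{lem:chain} and~\ref{lem:rank}, almost everywhere $|DF_l|\leq C|\nabla v_l|$ and $DF_l$ has rank at most $m$.

Fix $q>n$. On $B$ every closed form of positive degree in $L^q$ has a primitive in $W^{1,q}$ \cite{IL93}, and this primitive is bounded. Moreover, if $d\eta_i=\gamma_i$, then \eqref{eq:closed} and \eqref{eq:system} give $d\gamma_{i+1}=\gamma_i\wedge\beta=0$. Hence each $F_l$ has on $B$ a system of primitives of length $j$ in $W^{1,q}$.

Consider the $k$-spheres $\{|a|=\varrho,\ b=b_0\}\subset B$, where $1/2<\varrho<1$ and $|b_0|<1$. By Fubini's theorem, after passing to a subsequence, almost every such sphere $S$ has the following properties:
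\begin{enumerate}[(i)]
\item $\|v_l-u\|\to0$ and $|\nabla v_l|\to|\nabla u|$ in $L^p(S)$;
\item each $F_l|_S$ is admissible, and $|D(F_l|_S)|\leq C|\nabla v_l|$ a.e.\ on $S$;
\item for each $l$ the system of primitives for $F_l$ restricts to a system of primitives for $F_l|_S$ in $W^{1,q}(S)$.
\end{enumerate}
Fix such a sphere and identify it with $\Sb^k$, so that $u|_S=w$. By (iii) and Lemma~\ref{lem:invariant}(i),
\[
I(F_l|_S)=\pm\int_S\gamma_j=\pm\int_S d\eta_j=0\quad\text{for all }l.
\]
On the other hand, since $p\geq k$, properties (i) and (ii) allow us to apply Lemma~\ref{lem:invariant}(ii). It gives $I(F_l|_S)\to I(w)\neq0$, which is a contradiction.

If $m=2$, then $k_j=j+1$. So every $p\in[2,n)$ is covered by the choice $k=\lfloor p\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H1}]
Since $\Hb^1$ is complete, separable and purely $2$-unrectifiable, density for $p\geq2$ follows from Theorem~\ref{thm:approx}. For $1\leq p<2$ it fails by Theorem~\ref{thm:nondense} with $m=j=1$, as was first shown in \cite{DHLT14}.
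\end{proof}

\begin{thebibliography}{99}

\bibitem{AK00} L.~Ambrosio and B.~Kirchheim, Rectifiable sets in metric and Banach spaces, \emph{Math. Ann.} 318 (2000).

\bibitem{BF09} Z.~Balogh and K.~F\"assler, Rectifiability and Lipschitz extensions into the Heisenberg group, \emph{Math. Z.} 263 (2009).

\bibitem{Bet91} F.~Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} 167 (1991).

\bibitem{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BBI01} D.~Burago, Y.~Burago and S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem{CE21} P.~Creutz and N.~Evseev, An approach to metric space valued Sobolev maps via weak* derivatives, arXiv preprint, June 2021.

\bibitem{Dac08} B.~Dacorogna, \emph{Direct methods in the calculus of variations}, second edition, Springer, 2008.

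\bibitem{DHLT14} N.~DeJarnette, P.~Haj{\l}asz, A.~Lukyanenko and J.~Tyson, On the lack of density of Lipschitz mappings in Sobolev spaces with Heisenberg target, \emph{Conform. Geom. Dyn.} 18 (2014).

\bibitem{EGH26} B.~Esmayli, P.~Goldstein and P.~Haj{\l}asz, Differentiability of Lipschitz mappings into metric spaces: area and co-area formulas, arXiv:2609.09121.

\bibitem{EH22} B.~Esmayli and P.~Haj{\l}asz, Lipschitz mappings, metric differentiability, and factorization through metric trees, \emph{J. Lond. Math. Soc.} 106 (2022).

\bibitem{GT01} D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GH23} P.~Goldstein and P.~Haj{\l}asz, Smooth approximation of mappings with rank of the derivative at most 1, \emph{Calc. Var. Partial Differential Equations} 62 (2023).

\bibitem{Haj96} P.~Haj{\l}asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} 5 (1996).

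\bibitem{Haj09} P.~Haj{\l}asz, Density of Lipschitz mappings in the class of Sobolev mappings between metric spaces, \emph{Math. Ann.} 343 (2009).

\bibitem{Haj11} P.~Haj{\l}asz, Sobolev mappings: Lipschitz density is not an isometric invariant of the target, \emph{Int. Math. Res. Not.} (2011).

\bibitem{HS14} P.~Haj{\l}asz and A.~Schikorra, Lipschitz homotopy and density of Lipschitz mappings in Sobolev spaces, \emph{Ann. Acad. Sci. Fenn. Math.} 39 (2014).

\bibitem{HST14} P.~Haj{\l}asz, A.~Schikorra and J.~Tyson, Homotopy groups of spheres and Lipschitz homotopy groups of Heisenberg groups, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem{HL03} F.~Hang and F.~Lin, Topology of Sobolev mappings II, \emph{Acta Math.} 191 (2003).

\bibitem{HR08} R.~Hardt and T.~Rivi\`ere, Connecting rational homotopy type singularities, \emph{Acta Math.} 200 (2008).

\bibitem{HKST15} J.~Heinonen, P.~Koskela, N.~Shanmugalingam and J.~Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge Univ. Press, 2015.

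\bibitem{IL93} T.~Iwaniec and A.~Lutoborski, Integral estimates for null Lagrangians, \emph{Arch. Rational Mech. Anal.} 125 (1993).

\bibitem{Kir94} B.~Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem{Kirk98} W.~A.~Kirk, Hyperconvexity of $\mathbb R$-trees, \emph{Fund. Math.} 156 (1998).

\bibitem{Mag04} V.~Magnani, Unrectifiability and rigidity in stratified groups, \emph{Arch. Math.} 83 (2004).

\bibitem{Sco95} C.~Scott, $L^p$ theory of differential forms on manifolds, \emph{Trans. Amer. Math. Soc.} 347 (1995).

\bibitem{Stu94} K.-T.~Sturm, Analysis on local Dirichlet spaces I, \emph{J. Reine Angew. Math.} 456 (1994).

\bibitem{Sul77} D.~Sullivan, Infinitesimal computations in topology, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 47 (1977).

\bibitem{WY14} S.~Wenger and R.~Young, Lipschitz homotopy groups of the Heisenberg groups, \emph{Geom. Funct. Anal.} 24 (2014).

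\bibitem{Zus15} R.~Z\"ust, Some results on maps that factor through a tree, \emph{Anal. Geom. Metr. Spaces} 3 (2015).

\end{thebibliography}

\end{document}
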